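\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dens}{dens}
\numberwithin{equation}{section}

\begin{document}
\title[Critical dimensions for homogenization]{The Critical Dimensions for Stochastic Homogenization of Reaction-Diffusion Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homogenization for reaction-diffusion equations with general stationary ergodic ignition reactions in two dimensions. We assume only the usual hypothesis that excludes plateaus: no mixing, isotropy, or regularity of the Wulff shape is needed. The key step is the existence of front speeds for stationary monotone growth models in the plane. We then show that the result is false in all dimensions $d\ge3$. For $d\ge4$ even the Wulff shape may fail to exist, which disproves a conjecture of Lin and Zlato\v s. For a large class of reactions, however, the Wulff shape exists in every dimension as an $L^1$ limit.
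\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Background and informal discussion}
We study the equation
\begin{equation}\label{rd}
u_t=\Delta u+f(x,u,\om)\qquad\text{on }(0,\infty)\times\RR^d,
\end{equation}
with a stationary ergodic reaction $f$ and $0\le u\le1$. The functions $u^\ve(t,x):=u(t/\ve,x/\ve)$ solve
\begin{equation}\label{rde}
u^\ve_t=\ve\Delta u^\ve+\ve^{-1}f(\ve^{-1}x,u^\ve,\om).
\end{equation}
Homogenization means that they converge, as $\ve\to0$, to the characteristic function of a set that expands with a deterministic normal velocity $c^*(e)$, depending only on the outer normal $e$. That is, the limit solves
\begin{equation}\label{hj}
\bar u_t=c^*\left(-\frac{\nabla\bar u}{|\nabla\bar u|}\right)|\nabla\bar u|.
\end{equation}

For ignition reactions in dimensions $d\le3$, Lin and Zlato\v s \cite{LZ} proved that solutions with compactly supported data acquire a deterministic Wulff shape. They obtained homogenization when this shape has no corners. This covers isotropic media, but corners occur already for periodic reactions in the plane \cite{CLM,LZ}. They also conjectured that the transition zone between $u\approx0$ and $u\approx1$ has width $o(t)$ in every dimension \cite[Conjecture 1.12]{LZ}, which would give a Wulff shape for all $d$.

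Zhang and Zlato\v s \cite{ZZ1,ZZ2} later replaced the absence of corners by a quantitative independence hypothesis, adapting a method of Armstrong and Cardaliaguet \cite{AC}. They proved homogenization for $d\le3$ when $f$ has a finite range of dependence or is well approximated by such reactions, and obtained conditional results for $d\ge4$.

Here we determine what stationarity and ergodicity alone imply for these ignition reactions. \emph{They imply homogenization precisely when $d\le2$, and existence of a Wulff shape precisely when $d\le3$.} The case $d=1$ and the Wulff shape for $d\le 3$ are contained in \cite{LZ}; we prove the remaining claims.

\subsection{Relation to other homogenization results}
The Hamiltonian in \eqref{hj} need not be convex, so the subadditive ergodic theorem does not identify it. In the plane, we approximate \eqref{rd} by a lattice growth model and consider all slopes for which this model has an ergodic corrector. These slopes may leave gaps. We show that a front whose direction lies in a gap is, on the microscopic scale, a mixture of the two slopes at the ends of the gap. Its speed is then given by linear interpolation.

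Interpolation across such gaps is known from one-dimensional Markovian growth models and attractive particle systems; see Rezakhanlou \cite{Rez} and Bahadoran, Guiol, Ravishankar, and Saada \cite{BGRS}. A related strategy was used for one-dimensional viscous Hamilton-Jacobi equations by Kosygina and Yilmaz \cite{KY}. Our fronts need not be graphs, and we have neither independence nor an ordering of the gradients of correctors. We use instead a Sturm-type count of crossings together with a covering argument (Proposition \ref{P.key}).

The counterexample for $d=3$ borrows from Ziliotto \cite{Zil} the idea of long fast and slow structures that prevail on different scales. That work and its successors \cite{FS,Jin} concern Hamilton-Jacobi equations with a saddle in the original or effective Hamiltonian. We must produce the competition from a single scalar coefficient. The counterexample for $d\ge4$ builds on the deterministic example of Zlato\v s \cite{Z}, in which reaction runs along a tube without igniting its surroundings. The averaging that we use to construct stationary solutions is in the spirit of \cite{DH,CS}.

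\subsection{Hypotheses and main results}
We use the setting of \cite{LZ}. Let $\{\mathcal T_y\}_{y\in\RR^d}$ be a group of measure-preserving maps on a probability space $(\Omega,\mathcal F,\PP)$.
\begin{itemize}
\item[(R1)] $f$ is Lipschitz in $(x,u)$ with constant $M\ge1$ and vanishes at $u=0,1$. Also $f(x,u,\om)\ge f_0(u)$, where $f_0$ is Lipschitz, vanishes on $[0,\theta_0]\cup\{1\}$, and is positive on $(\theta_0,1)$, for some $\theta_0\in(0,1)$.
\item[(R2)] $f(x+y,u,\om)=f(x,u,\mathcal T_y\om)$.
\item[(R3)] Events invariant under all $\mathcal T_y$ have probability $0$ or $1$.
\end{itemize}
We call $f$ an \emph{ignition reaction} if, for some $\theta>0$, it vanishes for $u\le\theta$ and is non-increasing in $u\in[1-\theta,1]$. Let $c_0$ be the traveling front speed for $f_0$. The next hypothesis is written $f\in\mathcal F(f_0,M,\zeta,\xi)$ in \cite{LZ}.
\begin{itemize}
\item[(F)] There are $\zeta\in(0,c_0^2/4)$ and $\xi>0$ such that $f(x,u,\om)\ge\xi$ whenever
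\[\inf\{u'\ge0\mid f(x,u',\om)>\zeta u'\}\le u\le\theta_0.\]
\end{itemize}
Some such hypothesis is necessary, since otherwise even homogeneous reactions can form linearly growing plateaus (see \cite{ZZ1}). It holds trivially if $f$ vanishes for $u\le\theta_0$.

\begin{definition}
Let $u_\om$ and $u_{\om,e}$ solve \eqref{rd} with initial data $\frac{1+\theta_0}2\chi_{B_{R_0}(0)}$ and $\frac{1+\theta_0}2\chi_{\{x\cdot e<0\}}$, respectively, where $e\in\mathbb S^{d-1}$ and $R_0$ is from Lemma \ref{L.basic}(i) below.

(i) Let $\cS=\{se\mid e\in\mathbb S^{d-1},\ 0\le s<w(e)\}$ with $w$ continuous and positive. It is a \emph{Wulff shape} for $\om$ if for each $\delta>0$, as $t\to\infty$, we have $u_\om(t,\cdot)\to1$ uniformly on $(1-\delta)t\cS$ and $u_\om(t,\cdot)\to0$ uniformly outside $(1+\delta)t\cS$.

(ii) A number $c$ is a \emph{front speed} in direction $e$ for $\om$ if for each compact $K\subseteq\{x\cdot e>0\}$, as $t\to\infty$, we have $u_{\om,e}(t,\cdot)\to1$ uniformly on $(ce-K)t$ and $u_{\om,e}(t,\cdot)\to0$ uniformly on $(ce+K)t$.

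Either object is \emph{deterministic} if it exists and is the same for almost all $\om$.
\end{definition}

Write $B_r(A):=A+B_r(0)$ and $A^0_r:=A\setminus\overline{B_r(\partial A)}$. The width of the transition zone of $u$ is
\[
L_{u,\eta}(t):=\inf\left\{L>0\ \middle|\ \{u(t,\cdot)\ge\eta\}\subseteq B_L\big(\{u(t,\cdot)\ge1-\eta\}^0_{1/\eta}\big)\right\}.
\]
For open $A$ let $\Theta^{A,c^*}:=\{(t,x)\mid t>0,\ \bar v(t,x)>0\}$, where $\bar v$ is the viscosity solution of \eqref{hj} with any uniformly continuous datum that is positive on $A$ and negative outside $\overline A$.

\begin{thm}\label{T.2d}
Let $d=2$ and let $f$ be an ignition reaction satisfying {\rm(R1)--(R3)} and {\rm(F)}. Then \eqref{rd} has a deterministic front speed $c^*(e)>0$ in each direction, and $c^*$ is Lipschitz. Moreover, for any open $A\subseteq\RR^2$ the following holds almost surely. If $\alpha>0$, $\lim_{\ve\to0}\psi(\ve)=0$, and $0\le u^\ve\le1$ solve \eqref{rde} with
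\[
(\theta_0+\alpha)\chi_{A^0_{\psi(\ve)}}\le u^\ve(0,\cdot)\le\chi_{B_{\psi(\ve)}(A)}+\psi(\ve),
\]
then $u^\ve\to\chi_{\Theta^{A,c^*}}$ locally uniformly on $([0,\infty)\times\RR^2)\setminus\partial\Theta^{A,c^*}$.
\end{thm}

Our counterexamples have the form
\begin{equation}\label{gF}
f(x,u,\om)=g(x,\om)F(u),\qquad F(u):=(u-\tfrac14)_+(1-u),
\end{equation}
with $g$ stationary ergodic, uniformly Lipschitz, and bounded between positive constants. These are ignition reactions satisfying (R1)--(R3) and (F), with $\theta_0=\frac14$.

\begin{thm}\label{T.counter}
(i) For each $d\ge3$ there are a reaction \eqref{gF} and $e\in\mathbb S^{d-1}$ such that for almost every $\om$, equation \eqref{rd} has no front speed in direction $e$. In particular, homogenization fails for $A=\{x\cdot e<0\}$.

(ii) For each $d\ge4$ there is a reaction \eqref{gF} such that for almost every $\om$, equation \eqref{rd} has no Wulff shape and
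\[
\liminf_{t\to\infty}t^{-1}L_{u_\om,\eta}(t)>0\qquad\text{for all }\eta\in(0,10^{-3}].
\]
Hence Conjecture 1.12 in \cite{LZ} is false for every $d\ge4$.
\end{thm}

In (ii), the solution runs ahead only on a thin set. The last result shows that the shape theorem survives in all dimensions if such sets are ignored.

\begin{thm}\label{T.L1}
Let $d\ge1$ and assume {\rm(R1)--(R3)}. Assume that for each $\theta'<1$ there is $\kappa$ such that
\begin{equation}\label{quasi}
f(x,u,\om)\le\kappa f(x,u',\om)\qquad\text{whenever }0\le u\le u'\le\theta'.
\end{equation}
Then there is a bounded open convex set $\cS\ni0$ such that almost surely, $u_\om(t,t\,\cdot)\to\chi_{\cS}$ as $t\to\infty$, in $L^1(\RR^d)$ and locally uniformly on $\cS$.
\end{thm}

{\it Remarks.} 1. Condition \eqref{quasi} holds for \eqref{gF}. More generally, it holds whenever $f$ is non-decreasing in $u\in[0,\theta_0+\delta]$ for some $\delta>0$. By Theorem \ref{T.counter}(ii), the convergence outside $\overline\cS$ need not be locally uniform.

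2. Our counterexamples have long-range correlations. We do not decide whether a finite range of dependence suffices for homogenization when $d\ge4$, nor whether Theorem \ref{T.2d} has an analog for monostable reactions.

\subsection{Organization of the paper}
Section \ref{S.prel} lists the results that we quote. Section \ref{S.growth} treats planar growth models, and Section \ref{S.2d} deduces Theorem \ref{T.2d}. Theorems \ref{T.counter} and \ref{T.L1} are proved in Sections \ref{S.counter} and \ref{S.L1}.

\section{Preliminaries}\label{S.prel}

We extend reactions by $0$ to $u\notin[0,1]$ and write $B_r:=B_r(0)$. Solutions always take values in $[0,1]$.

\begin{lem}[{\cite[Lemmas 2.1, 2.2, 2.4]{LZ}}]\label{L.basic}
Assume {\rm(R1)}. The following hold with constants independent of $\om$.

(i) There are $\eta_0\in(0,\frac12)$ and $R_0$ such that for all $c<c_0$ and $\eta>0$ there is $\lambda$ with the following property. If $t_1\ge1$ and $u(t_1,x)\ge1-\eta_0$, or if $t_1\ge0$ and $u(t_1,\cdot)\ge\frac{1+\theta_0}2$ on $B_{R_0}(x)$, then $u(t,\cdot)\ge1-\eta$ on $B_{c(t-t_1)}(x)$ for all $t\ge t_1+\lambda$.

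(ii) There are $c',m'>0$ such that two solutions with $u(0,\cdot)\le u'(0,\cdot)$ on $B_r(y)$ satisfy $u(t,y)\le u'(t,y)+c'e^{-m'(r-c't)}$.

(iii) There is a continuous compactly supported $v\ge0$ with $\max v=v(0)=1-\eta_0$ and $\Delta v+f_0(v)\ge0$ in the sense of distributions.
\end{lem}

The barrier that proves (ii) is at least $1$ outside $B_r(y)$. So (ii) also holds when $u,u'$ correspond to two reactions that agree on $B_r(y)$.

For $A\subseteq\ZZ^d$, let $u_A$ solve \eqref{rd} with datum $\sup_{a\in A}v(\cdot-a)$, where $u_\emptyset:=0$. This datum is a subsolution, so $\partial_tu_A\ge0$. Let
\[
\tau_A(x):=\inf\{t\ge0\mid u_A(t,\cdot)\ge v(\cdot-x)\},\qquad\Psi_t(A):=\{x\in\ZZ^d\mid\tau_A(x)\le t\}.
\]
The comparison principle gives $\Psi_s(\Psi_t(A))\subseteq\Psi_{t+s}(A)$.

Let $A_e:=\{x\in\ZZ^d\mid x\cdot e\le0\}$. By Lemma \ref{L.basic}(i), each of $u_{A_e}$ and $u_{\om,e}$ lies below a time shift of the other. The same holds for $u_{\{0\}}$ and $u_\om$, and for solutions starting from parallel half-spaces. Hence front speeds can be defined using $u_{A_e}$, and their existence and values do not change when $\om$ is replaced by $\mathcal T_y\om$.

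\begin{thm}[{\cite{Z}, see \cite[Theorem 2.3]{LZ}}]\label{T.bw}
Assume {\rm(R1)}, {\rm(F)}, and $d\le3$. For each $\eta\in(0,\frac12)$ there are $\ell_\eta,m_\eta,T_\eta>0$ such that for all $\om$, $A\subseteq\ZZ^d$, $t\ge T_\eta$, and $x\in\RR^d$,
\begin{align}
u_A(t,x)\ge\eta&\ \Longrightarrow\ \dist(x,\Psi_t(A))\le\ell_\eta,\label{bw1}\\
u_A(t,x)\in[\eta,1-\eta]&\ \Longrightarrow\ \partial_tu_A(t,x)\ge m_\eta.\label{bw2}
\end{align}
\end{thm}

The cited theorem bounds $L_{u_A,\eta}(t)$. This gives \eqref{bw1} because for small $\eta$, each ball of radius $1/\eta$ contains a lattice translate of the support of $v$. The constants do not depend on $A$ because $u_A(0,\cdot)$ is supported within a fixed distance of the set where it equals $1-\eta_0$.

\begin{thm}[{\cite[Theorems 1.6 and 1.13(i)]{LZ}}]\label{T.LZ}
Let $d\le3$ and let $f$ be an ignition reaction satisfying {\rm(R1)--(R3)} and {\rm(F)}. The set of directions with a deterministic front speed is closed, and $c^*$ is positive and Lipschitz on it. If this set is $\mathbb S^{d-1}$, then the homogenization claim of Theorem \ref{T.2d} holds.
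\end{thm}

We use the multiparameter ergodic theorem \cite[Chapter 6]{K} in the following form. Almost surely, for every cube $Q$, the averages of an integrable stationary ergodic field over $LQ$ converge to its mean as $L\to\infty$. Applied to gradients, it shows that a uniformly Lipschitz random function with stationary ergodic increments almost surely equals $p\cdot x+o(|x|)$, where $p$ is its mean gradient.

\section{Front Speeds for Monotone Growth in the Plane}\label{S.growth}

\subsection{The model}
Fix $r\ge1$ and let $\mathcal N:=\{y\in\ZZ^2\mid|y|\le r\}$. A \emph{rule} is a family of subsets of $\mathcal N$ that is closed under taking supersets, does not contain $\emptyset$, and contains $\{y\}$ whenever $|y|\le1$. An \emph{environment} $\cA=(\cA_x)_{x\in\ZZ^2}$ assigns a rule to each site. It defines the growth map
\[
G(A):=\{x\in\ZZ^2\mid(A-x)\cap\mathcal N\in\cA_x\}.
\]
Fix $e\in\mathbb S^1$ that is \emph{rational}, that is, orthogonal to some $b\in\ZZ^2\setminus\{0\}$. Let
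\[
T(x):=\min\{n\ge0\mid x\in G^n(A_e)\}.
\]

\begin{thm}\label{T.growth}
If the law $P$ of the environment is invariant under $\ZZ^2$, then almost surely there is $\gamma>0$ such that $T(x)=\gamma(x\cdot e)_++o(|x|)$ as $|x|\to\infty$.
\end{thm}

By the ergodic decomposition, we may assume that $P$ is ergodic. We say that $U:\ZZ^2\to\ZZ$ is a \emph{solution at $x$} if
\begin{equation}\label{minmax}
U(x)=1+\min_{S\in\cA_x}\max_{y\in S}U(x+y).
\end{equation}
It is an \emph{entire solution} if this holds at all $x$, and then $G(\{U\le n\})=\{U\le n+1\}$. The function $T$ is a solution at each $x\notin A_e$.

Both $T$ and entire solutions change by at most $1$ between nearest neighbors. We extend them to $2$-Lipschitz functions on $\RR^2$ by bilinear interpolation. Then
\begin{equation}\label{Tbounds}
r^{-1}(x\cdot e)_+\le T(x)\le2(x\cdot e)_++4.
\end{equation}

\begin{lem}\label{L.step}
If $V$ is a solution at $x$, there is $x'\in x+\mathcal N$ with $V(x')\le V(x)-1$. If $U$ is either $T$ or an entire solution, we can also require $U(x')\ge U(x)-1$, and hence $(U-V)(x')\ge(U-V)(x)$.
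\end{lem}

\begin{proof}
Take $S$ attaining the minimum in \eqref{minmax} for $V$, and let $x'$ maximize $U$ on $x+S$. If $U$ is a solution at $x$, then \eqref{minmax} gives $U(x')\ge U(x)-1$. Otherwise $U=T\ge0$ and $T(x)=0$.
\end{proof}

\subsection{Correctors}
Let $X$ be the compact space of pairs $(\cA,U)$, where $U:\ZZ^2\to\ZZ$ vanishes at $0$ and changes by at most $1$ between nearest neighbors. The shift by $y\in\ZZ^2$ maps $(\cA,U)$ to $(\cA_{y+\cdot},U(y+\cdot)-U(y))$. The pairs in which $U$ is an entire solution for $\cA$ form a closed invariant set $X_0$.

Let $\cP\subseteq\RR^2$ be the set of mean gradients of $U$ under all ergodic measures on $X_0$ whose first marginal is $P$. For $E\subseteq\ZZ^2$, write $\dens E:=\limsup_{L\to\infty}L^{-2}\#(E\cap B_L)$.

\begin{definition}
An entire solution $U$ is \emph{regular with slope $p$} if $U(x)=p\cdot x+o(|x|)$ and the following hold.

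(a) For each $\ve>0$ we have $\lim_{R\to\infty}\dens N_{\ve,R}(U)=0$. Here $N_{\ve,R}(U)$ is the set of $y\in\ZZ^2$ that violate
\begin{equation}\label{flat}
|U(x)-U(y)-p\cdot(x-y)|\le\ve\max\{|x-y|,R\}\qquad\text{for all }x\in\RR^2.
\end{equation}

(b) We have $\inf_{\lambda\in\mathbb N}\beta_\lambda(U)=0$, where
\[
\beta_\lambda(U):=\limsup_{n\to\infty}\frac1{n\lambda}\sum_{|k|\le n}\big|U((k+1)\lambda b)-U(k\lambda b)-\lambda p\cdot b\big|.
\]
\end{definition}

\begin{lem}\label{L.corr}
For each $p\in\cP$, almost every environment has a regular solution with slope $p$. Moreover, $r^{-1}\le|p|\le2$ on $\overline\cP$, and each ray from the origin contains at most one point of $\overline\cP$.
\end{lem}

\begin{proof}
Consider an ergodic measure with mean gradient $p$. Then $U(x)=p\cdot x+o(|x|)$ almost surely, so the probability that $0\in N_{\ve,R}(U)$ tends to $0$ as $R\to\infty$. The ergodic theorem now gives (a). Birkhoff's theorem for the shift by $\lambda b$ gives
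\[
\EE\beta_\lambda(U)=2\lambda^{-1}\EE|U(\lambda b)-\lambda p\cdot b|\to0\qquad\text{as }\lambda\to\infty,
\]
and (b) follows. Since the first marginal is $P$, this proves the first claim.

Given $p,p'\in\cP$, take an environment that has entire solutions $U,U'$ with these slopes, both vanishing at $0$. Lemma \ref{L.step} yields points $x_k$ with $|x_k|\le rk$ and $U'(x_k)\le-k\le U(x_k)$. Any limit point $z$ of $-x_k/k$ satisfies $|z|\le r$ and $p\cdot z\le1\le p'\cdot z$. Thus $|p'|\ge r^{-1}$, while $|p'|\le2$ is clear. We also obtain
\[
\frac1{|p'|}-\frac1{|p|}\le r\left|\frac{p'}{|p'|}-\frac p{|p|}\right|.
\]
This inequality extends to $\overline\cP$ and proves the last claim.
\end{proof}

\subsection{Monotonicity between two correctors}
The following deterministic statement is the heart of the proof.

\begin{prop}\label{P.key}
Suppose that an environment has regular solutions $U_1,U_2$ with linearly independent slopes $p_1,p_2$, and that $e$ is a combination of $p_1,p_2$ with positive coefficients. Let $\nu\in\mathbb S^1$ satisfy $p_1\cdot\nu>0$ and $p_2\cdot\nu>0$. Let $E_R$ be the set of $y\in\ZZ^2$ with $y\cdot e\ge0$ for which $\min_{s\ge0}T(y+s\nu)$ is attained at some $s\ge R$. Then
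\begin{equation}\label{key}
\lim_{R\to\infty}\dens E_R=0.
\end{equation}
\end{prop}

The idea is that a point of $E_R$ forces the front to cross a level set of $U_1$ or $U_2$ with the wrong orientation. We trace such crossings back to the initial line, where they are rare by (b).

\begin{proof}
Note that $e\cdot\nu>0$ and $|p_i|\le2$. Let
\[
\delta:=\frac1{20r}\min\{e\cdot\nu,\ p_1\cdot\nu,\ p_2\cdot\nu\},\qquad\kappa:=\frac12\min\{r^{-1},\ p_1\cdot\nu,\ p_2\cdot\nu\}.
\]
We fix a small $\ve>0$, then take $R$ large, and finally $L$ large. The number $\ve$ and the constants $C$ depend only on $r,b,\nu,p_1,p_2$. Choose $b_i\in\{b,-b\}$ with $p_i\cdot b_i>0$. The hypothesis on $e$ gives $b_1=-b_2$.

\smallskip
{\it Step 1: covering.}
Let $E':=(E_R\cap B_L)\setminus(N_{\ve,R}(U_1)\cup N_{\ve,R}(U_2))$. For $y\in E'$, choose a minimizer $\ell_y\ge R$ and let $n_y:=T(y+\ell_y\nu)$. Then
\begin{equation}\label{ray}
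T\ge n_y\ \text{ on }y+[0,\infty)\nu,\qquad0\le T(y)-n_y\le2\ell_y,
\end{equation}
and $\ell_y+n_y\le CL$ by \eqref{Tbounds}. The Vitali covering lemma gives $Y\subseteq E'$ such that the balls $B_{\ell_y/\ve}(y)$ with $y\in Y$ are disjoint and
\begin{equation}\label{vitali}
\#E'\le C\sum_{y\in Y}\ell_y^2.
\end{equation}

For $y\in Y$, start from a lattice point nearest to $y+\ell_y\nu$ and apply Lemma \ref{L.step} with $V=T$ a total of $\lceil4\delta\ell_y\rceil+2$ times. For large $R$ all the points obtained are within $5r\delta\ell_y$ of $y+\ell_y\nu$. So they lie outside $A_e$, and the lemma does apply. The last point $z_y$ satisfies
\begin{equation}\label{z}
T(z_y)\le n_y-4\delta\ell_y,\qquad|z_y-y-\ell_y\nu|\le\tfrac14\ell_y,\qquad p_i\cdot(z_y-y)\ge\kappa\ell_y\quad(i=1,2).
\end{equation}
By \eqref{ray} and \eqref{z}, it is not on the line $y+\RR\nu$. Hence $z_y\in y+\RR\nu-(0,\infty)b_i$ for exactly one $i$, and we put $y$ in the corresponding class $Y_i$.

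Fix $i$ and write $U,p,b$ for $U_i,p_i,b_i$. Call the points of $y+\RR\nu+(0,\infty)b$ \emph{left of $y$}, and those of $y+\RR\nu-(0,\infty)b$ \emph{right of $y$}. So $z_y$ is right of $y$ for all $y\in Y_i$.

\smallskip
{\it Step 2: two families of curves.}
Let $w:=T-U$ and $y\in Y_i$. By \eqref{flat} and \eqref{z}, we have $U(z_y)-U(y)\ge(\kappa-2\ve)\ell_y\ge0$. Therefore
\begin{equation}\label{wz}
w(z_y)\le w(y)-4\delta\ell_y.
\end{equation}

Apply Lemma \ref{L.step} repeatedly from $z_y$, so that $T$ decreases and $w$ does not increase. The resulting sequence reaches $A_e$ in at most $CL$ steps. Let $\Pi_y$ be the polygonal path through it, stopped at its first point $q_y$ on the line $\RR b$. Then $|q_y|\le CL$.

Next apply the lemma repeatedly from $x_0:=y$, so that $U$ decreases and $w$ does not decrease. This gives an infinite sequence $x_k$ with $U(x_k)-U(y)\le-k\le-r^{-1}|x_k-y|$. It tends to infinity, and by \eqref{flat} it lies in the convex set
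\[
\cC_y:=\{x\mid p\cdot(x-y)+\kappa|x-y|\le\ve R\}.
\]
Let $\Gamma_y$ be the doubly infinite curve formed by the polygonal path through the $x_k$ and the ray $y+[0,\infty)\nu$. We claim that
\begin{equation}\label{sep}
\begin{gathered}
\text{if $x,x'\notin\cC_y$, with $x$ left of $y$ and $x'$ right of $y$,}\\
\text{then each path from $x$ to $x'$ meets $\Gamma_y$.}
\end{gathered}
\end{equation}
Suppose that some path does not. Close it up by the three segments through $x'$, $x'+s\nu$, $x+s\nu$, $x$, with $s$ large. The function defining $\cC_y$ increases in direction $\nu$ at rate at least $\kappa$, so these segments avoid $\cC_y$. The loop therefore meets $\Gamma_y$ exactly once, transversally, on the ray. Its winding number about a point moving along $\Gamma_y$ thus changes exactly once, by $\pm1$. This is impossible because it vanishes at both ends of $\Gamma_y$. So \eqref{sep} holds. Note also that $z_y\notin\cC_y$, by \eqref{z}.

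\smallskip
{\it Step 3: crossings on the initial line.}
Consider the square
\[
Q_y:=\{(n,a)\in\RR^2\mid n_y-n\in[\delta\ell_y,3\delta\ell_y]\ \text{ and }\ w(y)-a\in[\delta\ell_y,3\delta\ell_y]\}.
\]
By \eqref{ray} and \eqref{z}, its points satisfy
\begin{equation}\label{height}
0\le n\le CL,\qquad|n-a-U(y)|\le3\ell_y.
\end{equation}
Fix $(n,a)$ and let $Y(n,a):=\{y\in Y_i\mid(n,a)\in Q_y\}$. The function $\Phi:=\max\{T-n,w-a\}$ is $4$-Lipschitz. Since the steps of our paths have length at most $r$, we get from \eqref{ray}, \eqref{z}, and \eqref{wz} that for large $R$,
\begin{equation}\label{signs}
\Phi\ge\tfrac12\delta R\ \text{ on }\Gamma_y,\qquad\Phi\le-\tfrac12\delta R\ \text{ on }\Pi_y\qquad\text{for all }y\in Y(n,a).
\end{equation}
In particular, none of these paths $\Pi_y$ meets $\Gamma:=\bigcup_{y\in Y(n,a)}\Gamma_y$.

Take distinct $y,y'\in Y(n,a)$ and let $\rho:=|y-y'|\ge(\ell_y+\ell_{y'})/\ve$. Then \eqref{flat} and \eqref{height} give $|p\cdot(y'-y)|\le4\ve\rho$. As $p\cdot\nu>0$ and $\ve$ is small, the distance from $y'$ to $y+\RR\nu$ is at least $c\rho$, with $c>0$ independent of $\ve$. After exchanging the two points if necessary, $y'$ is left of $y$. Since $|z_{y'}-y'|\le2\ve\rho$, the point $z_{y'}$ is also left of $y$. It is outside $\cC_y$ because
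\[
p\cdot(z_{y'}-y)+\kappa|z_{y'}-y|\ge(\tfrac12\kappa-8\ve)\rho>\ve R.
\]
Now \eqref{sep}, applied to $\Pi_y\cup[q_y,q_{y'}]\cup\Pi_{y'}$, shows that $\Gamma$ meets the segment $[q_y,q_{y'}]$. In particular $q_y\ne q_{y'}$.

If $C_*$ is a large constant, then $q_*:=C_*Lb$ lies beyond all the $q_y$ in direction $b$. It is also left of each $y\in Y_i$ and outside $\cC_y$. So $\Gamma$ meets $[q_y,q_*]$ for each $y\in Y(n,a)$, by the same argument.

Therefore, as we move along $\RR b$ in direction $b$, each $q_y$ with $y\in Y(n,a)$ is followed by a point of $\Gamma$ before we reach the next such $q_{y'}$ or $q_*$. On $\RR b$ we have $0\le T\le4$, and $n\ge0$. So for large $R$, \eqref{signs} gives
\[
U(q_y)\ge-a+\tfrac12\delta R,\qquad U\le-a-\tfrac12\delta R+4\quad\text{on }\Gamma\cap\RR b.
\]

\smallskip
{\it Step 4: counting.}
Fix $\lambda\in\mathbb N$. Let $\tilde U$ be the piecewise linear function on $\RR b$ that agrees with $U$ on $\lambda\ZZ b$, so that $|\tilde U-U|\le2\lambda|b|$. If $R$ is large depending on $\lambda$, Step 3 shows that $\tilde U$ crosses the level $-a$ downwards at least $\#Y(n,a)$ times within $B_{CL}$. Integration in $a$ gives
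\[
\int_\RR\#Y(n,a)\,da\le\sum_{|k|\le CL/\lambda}\big(U(k\lambda b)-U((k+1)\lambda b)\big)_+\le C\beta_\lambda(U)L+o(L),
\]
where we used $p\cdot b>0$. Integrating over $n\in[0,CL]$, we obtain
\[
4\delta^2\sum_{y\in Y_i}\ell_y^2=\sum_{y\in Y_i}|Q_y|\le C\beta_\lambda(U_i)L^2+o(L^2).
\]
Together with \eqref{vitali}, this shows that for any $\lambda_1,\lambda_2$ and all large $R$,
\[
\dens E_R\le\sum_{i=1}^2\big(C\beta_{\lambda_i}(U_i)+\dens N_{\ve,R}(U_i)\big).
\]
Properties (a) and (b) now yield \eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{T.growth}}
Let $\cP_0$ be a countable dense subset of $\cP$. Almost every environment has a regular solution for each slope in $\cP_0$. Almost every environment is also such that, for each square $Q$, the empirical measures of its shifts over $LQ$ converge to $P$. Fix an environment with both properties.

Let $\overline T$ be any locally uniform limit of $L_k^{-1}T(L_k\,\cdot)$ with $L_k\to\infty$. By \eqref{Tbounds},
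\begin{equation}\label{Tbar}
r^{-1}(x\cdot e)_+\le\overline T(x)\le2(x\cdot e)_+.
\end{equation}
It suffices to show that $\overline T(x)=\gamma(x\cdot e)_+$ with $\gamma$ determined by $\cP$ and $e$.

\smallskip
{\it Case 1: $\gamma e\in\overline\cP$ for some $\gamma>0$.}
Let $U$ be an entire solution with slope $p\in\cP_0$. Let $m$ be the smallest integer greater than $\sup_{B_{4rL}}|U(x)-\gamma e\cdot x|$. Within $B_{4rL}\cap\ZZ^2$ we then have $\{U\le-m\}\subseteq A_e\subseteq\{U\le m\}$.

For $x\in B_L$ and large $L$ we have $T(x)\le3L$. For $n\le3L$, whether $x\in G^n(A)$ depends only on $A\cap B_{4rL}$. Monotonicity of $G$ thus gives $|T-U|\le m$ on $(B_L\cap\ZZ^2)\setminus A_e$. Since $m\le4rL|p-\gamma e|+o(L)$, letting $p\to\gamma e$ proves the claim.

\smallskip
{\it Case 2: there is no such $\gamma$.}
Fix a closed square $Q\subseteq\{x\cdot e>0\}$. Let $\pi$ be a subsequential limit of the empirical measures of the pairs $(\cA_{y+\cdot},T(y+\cdot)-T(y))$ over $y\in L_kQ\cap\ZZ^2$. Then $\pi$ is invariant, is supported on $X_0$, and has first marginal $P$.

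As $P$ is ergodic, almost all ergodic components of $\pi$ have first marginal $P$ too. So $\pi$-almost surely $U(x)=q\cdot x+o(|x|)$ with a random slope $q\in\cP$. In particular $\cP\neq\emptyset$. Summing the discrete gradient of $T$ over $L_kQ$ gives
\begin{equation}\label{bary}
\frac1{|Q|}\int_Q\nabla\overline T\,dx=\int q\,d\pi.
\end{equation}

Let $I\ni e$ be the maximal open arc of $\mathbb S^1$ that contains no direction of a point of $\overline\cP$. Its length is less than that of a half-circle. Otherwise there would be $z$ with $e\cdot z>0$ and $q\cdot z\le0$ for all $q\in\cP$. Then \eqref{bary}, for all $Q$, would give $z\cdot\nabla\overline T\le0$ almost everywhere, contradicting \eqref{Tbar}.

Let $p_1^*,p_2^*\in\overline\cP$ correspond to the endpoints of $I$. They are linearly independent, and $e$ is their combination with positive coefficients. Take any unit $\nu$ with $p_1^*\cdot\nu>0$ and $p_2^*\cdot\nu>0$. Proposition \ref{P.key} applies to $\nu$ and to slopes $p_i\in\cP_0$ close enough to $p_i^*$.

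The event
\[
O_R:=\Big\{U(2R\nu)<\min_{0\le s\le R}U(s\nu)\Big\}
\]
depends on finitely many values of $U$. If the shift of $T$ by $y\in L_kQ$ belongs to it, then $y\in E_R$. Hence $\pi(O_R)\le C_Q\dens E_R\to0$ as $R\to\infty$. If $q\cdot\nu<0$, then $O_R$ occurs for all large $R$. By Fatou's lemma, $q\cdot\nu\ge0$ almost surely.

Using a countable dense set of such $\nu$, we see that $q$ lies in the closed cone spanned by $p_1^*,p_2^*$. By the choice of $I$ and Lemma \ref{L.corr}, this means that $q\in\{p_1^*,p_2^*\}$ almost surely.

Define $z^*$ by $p_1^*\cdot z^*=p_2^*\cdot z^*=1$, so that $e\cdot z^*>0$. Since $Q$ was arbitrary, \eqref{bary} gives $z^*\cdot\nabla\overline T=1$ almost everywhere on $\{x\cdot e>0\}$. With \eqref{Tbar}, this proves the claim for $\gamma:=(e\cdot z^*)^{-1}$. \qed

\section{From Growth Models to Homogenization}\label{S.2d}

We assume here the hypotheses of Theorem \ref{T.2d}. Given $h,r$, define
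\[
\cA_x:=\{S\subseteq\mathcal N\mid x\in\Psi_h(x+S)\}.
\]
For large $h$ these are rules, by Lemma \ref{L.basic}(i) and the comparison principle. They form a $\ZZ^2$-stationary environment, and its growth map satisfies $G(A)\subseteq\Psi_h(A)$. The next lemma is an approximate converse.

\begin{lem}\label{L.restart}
For each $\ve\in(0,1)$ there are $h,r,t_0$ such that for all $\om$, $A\subseteq\ZZ^2$, and $t\ge t_0$,
\[
\Psi_{t+(1-\ve)h}(A)\subseteq G(\Psi_t(A)).
\]
\end{lem}

\begin{proof}
Let $\alpha:=\min\{\frac\theta2,\frac18,\ve m_{\theta/2}/M\}$ and $t_0:=T_\alpha$. By Lemma \ref{L.basic}(i), there is $t_1\ge T_{\theta/2}$ such that for each $B\subseteq\ZZ^2$ we have $u_B(t_1,\cdot)\ge1-\alpha$ within distance $\ell_\alpha$ of $B$. By the same lemma and \eqref{bw1}, there is $t_2$ such that $u_B(s,x)\ge\frac14$ implies $\tau_B(x)\le s+t_2$. Take a large $h\ge\ve^{-2}(t_1+t_2)$.

Let $x\in\Psi_{t+(1-\ve)h}(A)$ and $B:=\Psi_t(A)\cap(x+\mathcal N)$. As in the proof of \cite[Theorem 1.6(i)]{LZ}, the function
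\[
W(s,y):=u_B(t_1+(1+\ve)s,y)+\alpha
\]
is a supersolution of \eqref{rd} for $s\ge0$. Indeed, we need $\ve\partial_tu_B\ge f(y,u_B+\alpha,\om)-f(y,u_B,\om)$. The right side is non-positive unless $u_B\in[\frac\theta2,1-\frac\theta2]$, and in that case \eqref{bw2} applies.

By \eqref{bw1} and the choice of $t_1$, we have $u_A(t,\cdot)\le W(0,\cdot)$ on $B_{r-\ell_\alpha}(x)$. Apply Lemma \ref{L.basic}(ii) to $u_A(t+\cdot,\cdot)$ and the solution with datum $\min\{1,W(0,\cdot)\}$. If $r$ is large depending on $h$ and $\alpha$, this gives
\[
\tfrac12\le u_A(t+(1-\ve)h,x)\le u_B(t_1+(1-\ve^2)h,x)+2\alpha.
\]
Hence $\tau_B(x)\le t_1+(1-\ve^2)h+t_2\le h$, which means that $x\in G(\Psi_t(A))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.2d}]
Let $e$ be rational. For $j\ge2$, consider the growth model from Lemma \ref{L.restart} with $\ve=1/j$. By Lemma \ref{L.basic}(ii), $\Psi_{t_0}(A_e)$ lies within a bounded distance of $A_e$, so it is contained in $G^{n_0}(A_e)$ for some $n_0$. Iteration gives
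\[
G^n(A_e)\subseteq\Psi_{nh}(A_e),\qquad\Psi_{t_0+n(1-\ve)h}(A_e)\subseteq G^{n+n_0}(A_e).
\]
Therefore $(1-\ve)h(T-n_0-1)\le\tau_{A_e}\le hT$ on $\ZZ^2$. By Theorem \ref{T.growth}, almost surely there are $\gamma_j>0$ such that for each $j$,
\[
(1-j^{-1})\gamma_j(x\cdot e)_+-o(|x|)\le\tau_{A_e}(x)\le\gamma_j(x\cdot e)_++o(|x|).
\]
So $(1-j^{-1})\gamma_j\le\gamma_k$ for all $j,k$. It follows that $\gamma_j$ converges to some $\gamma\in(0,\infty)$, and that $\tau_{A_e}(x)=\gamma(x\cdot e)_++o(|x|)$ on $\ZZ^2$.

Then $1/\gamma$ is a front speed in direction $e$. The convergence to $1$ behind the front follows from Lemma \ref{L.basic}(i), and the convergence to $0$ ahead of it follows from \eqref{bw1}. The front speed is invariant under all $\mathcal T_y$, so it is deterministic by (R3). Rational directions are dense, and Theorem \ref{T.LZ} finishes the proof.
\end{proof}

\section{Counterexamples in Higher Dimensions}\label{S.counter}

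Both examples consist of thin, strongly reactive sets in a weakly reactive background. Throughout this section $f$ has the form \eqref{gF}.

\begin{lem}\label{L.fuse}
Let $K\ni0$ be a connected finite union of segments and closed balls, and let $\rho>0$. There is $N\ge1$ such that if $g=N$ on $B_\rho(K)$ and $u(t_1,\cdot)\ge0.3$ on $B_\rho(0)$, then $u\ge0.9$ on $[t_1+1,\infty)\times K$.
\end{lem}

\begin{proof}
By \cite{AW}, the solution of $w_t=\Delta w+F(w)$ with datum $0.3\chi_{B_R}$ tends to $1$ locally uniformly if $R$ is large. So there are $t_*,R_*$ such that the solution with the same datum and zero boundary values on $\partial B_{R_*}$ is at least $0.9$ on $[t_*,2t_*]\times B_{R+1}$.

Rescale space by $N^{-1/2}$ and time by $N^{-1}$, with $R_*N^{-1/2}<\rho$. This gives a subsolution centered at any point of $K$. It carries the lower bound along a step of length at most $N^{-1/2}$ in $K$, in any time from $[t_*/N,2t_*/N]$. Each point of $K$ is reached from $0$ in $O(N^{1/2})$ steps, and steps of length zero may be added. The claim follows for large $N$.
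\end{proof}

\subsection{Proof of Theorem \ref{T.counter}(i)}
It suffices to treat $d=3$, since $g$ can be taken independent of any further variables. Let $e:=(e_1+e_2)/\sqrt2$. We build stacked planar networks in which a node ignites quickly only if \emph{both} of its predecessors burn. A complete network carries a fast front, while a missing diagonal of nodes holds the front back.

\smallskip
{\it The medium.}
Brownian motion will have generator $\Delta$. From distance $s$ to the center of a ball of radius $a\le s$, it hits this ball with probability $a/s$. By inclusion-exclusion and the strong Markov property, from the origin it hits $\overline{B_{1/5}(-e_1)}\cup\overline{B_{1/5}(-e_2)}$ with probability at least
\[
\frac25\left(1-\frac{1/5}{\sqrt2-1/5}\right)>\frac13.
\]
Fix $t_0,\rho_0>0$ such that from each point of $B_{\rho_0}$, it hits this union by time $t_0$ with probability at least $\frac13$. Let $\Lambda:=4(t_0+1)$. We will choose a large $D\ge2\Lambda$, and then small $\rho<\min\{\rho_0,\frac1{40}\}$ and $g_0\in(0,1)$.

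Let
\[
K:=\bigcup_{a=1,2}\Big([0,(D-1)e_a]\cup\overline{B_{1/5}((D-1)e_a)}\Big),\qquad K':=\overline{B_{2\rho}(K)},
\]
and take $N$ from Lemma \ref{L.fuse}. For $m\in\ZZ^3$, we call $Dm+K'$ the \emph{cell} $m$. The cells are disjoint, and each is a union of two tubes and two balls, which we call its \emph{pieces}.

Let $X_i,Y_i$ ($i\in\ZZ$) be independent and uniform on $[0,1]$. Call the cell $m$ \emph{active} if $X_{m_3}>Y_{m_1-m_2}$. Fix a Lipschitz $\varphi$ with $\chi_{B_\rho(K)}\le\varphi\le\chi_{K'}$ and let
\[
g(x):=g_0+(N-g_0)\sum_{m\text{ active}}\varphi(x-Dm).
\]
This field is stationary and ergodic under $D\ZZ^3$. An independent uniform shift from $[0,D)^3$ makes it so under $\RR^3$. Shifts do not affect front speeds, so we ignore this one.

Fix $k\in\mathbb N$. With probability at least $1/(2k^2)$, the largest of the variables $X_i,Y_i$ with $|i|\le k^2n$ is an $X_i$ with $|i|\le n$. By Fatou's lemma and the Hewitt-Savage law, this almost surely happens for infinitely many $n$. The same is true with $X$ and $Y$ exchanged. Letting $k\to\infty$, we see that almost surely each of the following holds along some sequence $n\to\infty$, with $R_n/n\to\infty$.
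\begin{itemize}
\item[(A)] For some $i=o(n)$, all cells with $m_3=i$ and $|m_1-m_2|\le R_n$ are active.
\item[(B)] For some $j=o(n)$, no cell with $m_1-m_2=j$ and $|m_3|\le R_n$ is active.
\end{itemize}
Fix such a medium, let $u:=u_{\om,e}$, and suppose that $c$ is a front speed in direction $e$.

\smallskip
{\it A lower bound on $c$.}
Say that the cell $m$ \emph{burns from time $t$} if $u\ge0.9$ on $[t,\infty)\times(Dm+K)$. By Lemma \ref{L.fuse}, active cells with $m_1+m_2=-1$ burn from time $1$.

Suppose that the cells $m-e_1$ and $m-e_2$ burn from time $t$. Since $u$ is a supersolution of the heat equation, the choice of $t_0$ gives $u(t+t_0,\cdot)\ge0.3$ on $B_\rho(Dm)$. So the cell $m$, if active, burns from time $t+t_0+1$. Under (A), induction on $m_1+m_2$ gives
\[
u\big((2n+2)(t_0+1),\,D(n,n,i)\big)\ge0.9.
\]
Hence $c\ge2\sqrt2D/\Lambda$.

\smallskip
{\it An upper bound on $c$.}
Let $l(m):=\min\{m_1,m_2\}$. Let $H(t,x)$ be the probability that Brownian motion from $x$ hits $K'$ by time $t$, with $H:=0$ for $t\le0$. Define
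\[
W(t,x):=\exp\Big(\frac{2Dt}\Lambda-x_1-x_2-D\Big)+\sum_{m_1\ne m_2}e^{g_0(t-\Lambda l(m))}H(t-\Lambda l(m),x-Dm).
\]
We claim that $D,\rho,g_0$ can be chosen so that
\begin{equation}\label{cold}
W<\tfrac14\quad\text{on the cell $m$ for $t\le\Lambda l(m)$, whenever }m_1\ne m_2.
\end{equation}

As $W$ increases in $t$, we can take $t=\Lambda n$ with $n:=l(m)$. Let $x$ be in the cell $m$. The first term of $W$ is at most $e^{1-D}$. Only cells $m'$ with $k:=n-l(m')\ge1$ contribute to the sum, and such a cell has distance at least $D(k-1)+\frac12$ from $x$. We bound $H$ by the sum of the hitting probabilities of the pieces, and distinguish three kinds of pieces.

First, a piece at distance $s\ge D/4$ from $x$ has $k\le8s/D$. For large $D$ it contributes at most
\[
6\exp\Big(\Lambda k-\frac{s^2}{12\Lambda k}\Big)\le6e^{-s}.
\]
The sum over all such pieces tends to $0$ as $D\to\infty$, uniformly in $\rho,g_0$. The same Gaussian bound shows that the series defining $W$ converges locally uniformly. The remaining pieces have $k=1$, and their number is bounded by a universal constant.

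Second, consider a remaining tube, with axis $\sigma$. The function $\int_\sigma|\cdot-y|^{-1}dy$ is harmonic off $\sigma$, at least $\log\frac1{2\rho}$ on the tube, and at most $2D$ at $x$. So the tube contributes at most $2De^\Lambda/\log\frac1{2\rho}$, which tends to $0$ as $\rho\to0$.

Third, at most one ball remains. Two such balls would be centered at $Dm''-e_1$ and $Dm''-e_2$ for a single $m''\in\{m,m+e_1,m+e_2\}$. They belong to the cells $m''-e_1$ and $m''-e_2$. But $l(m''-e_1)<n$ and $l(m''-e_2)<n$ force $m''_1=m''_2=n$, and hence $m_1=m_2$. The center of the one possible ball is at distance at least $1-2\rho$ from $x$. So it contributes at most $e^{g_0\Lambda}(\frac15+2\rho)/(1-2\rho)$.

Since $\frac15<\frac14$, this proves \eqref{cold} for large $D$ and then small $\rho,g_0$.

Consider any medium in which no cell with $m_1=m_2$ is active. On each other cell $m$, we have $W\ge1$ after time $\Lambda l(m)$. Away from these space-time sets, we have $W_t-\Delta W\ge g_0W\ge gF(W)$, by \eqref{cold} and $F(u)\le u$. We apply the comparison principle there, on successive time intervals $[\Lambda n,\Lambda(n+1)]$. It shows that a solution that is below $W$ at some time remains so.

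Now assume (B). Let $u'$ have the same datum as $u$, in the medium obtained by deactivating all cells with $m_1-m_2=j$. Then
\[
u'(t,x)\le W\big(t+\Lambda(|j|+1),\,x-Dje_1\big),
\]
because the first term of $W$ ensures this at $t=0$. By \eqref{cold}, $u'\le\frac14$ at
\[
(t,x)=\big(\Lambda(n-|j|-1),\,D(n+1+j,n,0)\big).
\]
The two media agree on $\{|x_3|\le DR_n\}$, so Lemma \ref{L.basic}(ii) gives $u\le\frac14+o(1)$ at this point. Hence $c\le\sqrt2D/\Lambda$, contradicting the lower bound. \qed

\subsection{Proof of Theorem \ref{T.counter}(ii)}
The medium and the supersolution below depend only on $(x_1,x')\in\RR\times\RR^3$. We write the proof for $d=4$; it is the same for $d>4$.

\smallskip
{\it The medium.}
With $D$ large and $k\ge0$, let
\[
s_k:=2^kD,\qquad L_k:=s_k^2,\qquad Z_k:=L_k\ZZ\times s_k\ZZ^3.
\]
Let $\Omega$ be the compact group of sequences $\om_k\in\RR^4/Z_k$ with $\om_{k+1}\equiv\om_k$ modulo $Z_k$, equipped with Haar measure. Translations by $\RR^4$ form a dense subgroup, so they act ergodically. The \emph{segments of generation $k$} are
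\[
[0,\tfrac12L_k]\times\{(\tfrac12s_k,0,0)\}+z-\om_k,\qquad z\in Z_k.
\]
The lines carrying them have distance at least $s_k/2$ from the lines of all later generations. All the lines lie in one translate of $\RR\times\frac D2\ZZ^3$.

Take $N$ from Lemma \ref{L.fuse} for $K=[0,10e_1]\cup\overline{B_{1/4}(10e_1)}$ and $\rho=\frac14$. Let $g\in[g_0,N]$ be a fixed Lipschitz function of the distance to the union of all segments, equal to $N$ at distances up to $1$ and to $g_0$ at distances at least $2$. The constant $g_0$ is chosen below.

\smallskip
{\it A supersolution.}
The function $P(x'):=2(1+|x'|^2)^{-1/4}$ satisfies $\Delta P<0$ on $\RR^3$. Also $P\ge1$ for $|x'|\le2$, and $P<\frac18$ for $|x'|\ge256$. For a segment $I=[a_I,a_I+\frac12L_k]\times\{x_I'\}$ of generation $k$, let
\[
P_I(x):=\varphi_I(x_1)\,\varphi(|x'-x_I'|/s_k)\,P(x'-x'_I).
\]
Here $\varphi,\varphi_I$ are smooth cutoffs with values in $[0,1]$. We take $\varphi=1$ on $[0,\frac1{16}]$ and $\varphi=0$ on $[\frac18,\infty)$. We take $\varphi_I=1$ within distance $2$ of $[a_I,a_I+\frac12L_k]$, $\varphi_I=0$ beyond distance $L_k/8$, and $|\varphi_I''|\le CL_k^{-2}$. Then $P_I\ge1$ on $B_2(I)$ and, with universal $c,C>0$,
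\begin{equation}\label{PI}
-\Delta P_I\ge c\chi_{\{P_I\ge1/8\}}-Cs_k^{-5/2}\chi_{\operatorname{supp}P_I}.
\end{equation}

Supports within one generation are disjoint. Suppose that $x$ lies in supports from generations $k_0<k_1<\cdots$. Its distance from the lines of generation $k_j$ is at least $\frac38s_{k_{j-1}}$ for $j\ge1$. So the values $P_I(x)$, apart from the one of the earliest generation, sum to at most $CD^{-1/2}$. If $x\in B_2(I)$, then $I$ is this earliest segment.

Let $t_I:=(a_I-10)/2$ and
\[
W(t,x):=e^{2t-x_1}+C_1\sum_{k\ge0}s_k^{-1/2}e^{(2t-x_1)/L_k}+\sum_I\chi_{\{t>t_I\}}P_I(x).
\]
The times $t_I$ form a discrete set, and $W$ jumps upwards at them. If $t>t_I$, then $x_1-2t\le L_k$ on $\operatorname{supp}P_I$. Also,
\[
(\partial_t-\Delta)e^{(2t-x_1)/L_k}\ge s_k^{-2}e^{(2t-x_1)/L_k}.
\]
So for a universal $C_1$ the middle sum absorbs the errors in \eqref{PI}, and in the sense of distributions,
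\begin{equation}\label{Wineq}
W_t-\Delta W\ge e^{2t-x_1}+c\sum_I\chi_{\{t>t_I\}}\chi_{\{P_I\ge1/8\}}.
\end{equation}
If $D$ is large, we also have
\begin{equation}\label{Wsmall}
W(t,x)\le\tfrac18+\chi_{\{t>t_I\}}P_I(x)\qquad\text{when }x_1\ge2t+8,
\end{equation}
where $I$ is the earliest segment with $x\in\operatorname{supp}P_I$. The last term is absent if there is no such segment.

On $B_2(I)$ we have $W\ge1$ for $t>t_I$, and $W\le\frac18$ for $t\le t_I$ by \eqref{Wsmall}. So $g=g_0$ wherever $F(W)>0$. At such points \eqref{Wsmall} shows that either $x_1<2t+8$, or $P_I\ge\frac18$ for some $I$ with $t>t_I$. By \eqref{Wineq}, $W$ is a supersolution if we choose $g_0:=\min\{c,e^{-8}\}$.

It follows that $u_\om(t,x)\le W(t+t',x)$ for some $t'$. For large $D$, each ball of radius $1000$ contains a point at distance at least $256$ from all the lines. Hence for all large $t$,
\begin{equation}\label{holes}
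\inf_{B_{1000}(x)}u_\om(t,\cdot)\le\tfrac14\qquad\text{whenever }x_1\ge3t.
\end{equation}

\smallskip
{\it Propagation along the segments.}
Let $\xi_k\in[0,L_k)$ be the first coordinate of $\om_k$. The events $\{\xi_k<L_k/4\}$ with $k\ge1$ are independent and have probability $\frac14$. By the Borel-Cantelli lemma, almost surely for each large $n$, one of them occurs with $k\in[0.6n,0.9n]$.

For $t\in[2^n,2^{n+1}]$, this $k$ has $s_k=o(t)$ and $L_k/t\to\infty$. Some segment of generation $k$ contains $y+[0,L_k/4]e_1$ for a point $y$ with $y_1=0$ and $|y|\le s_k$. By Lemma \ref{L.basic}(i), $u_\om\ge0.9$ on $B_{1/4}(y)$ from some time $o(t)$ on. Lemma \ref{L.fuse} advances this bound by $10e_1$ per unit time. So for all large $t$ there is $y^t\in B_{11t}$ with
\[
y^t_1\ge9t\qquad\text{and}\qquad u_\om(t,y^t)\ge0.9.
\]
Together with \eqref{holes}, this gives $L_{u_\om,\eta}(t)\ge6t$ for all $\eta\le10^{-3}$.

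If $\cS$ were a Wulff shape, all limit points of $y^t/t$ would lie in $\overline\cS$. Then $\cS$ would contain a closed ball inside $\{x_1>3\}$, contradicting \eqref{holes}. \qed

\section{The Wulff Shape in All Dimensions}\label{S.L1}

\begin{proof}[Proof of Theorem \ref{T.L1}]
As noted in Section \ref{S.prel}, we may replace $u_\om$ by $u:=u_{\{0\}}$. By Lemma \ref{L.basic}(i), $\tau_{\{0\}}$ differs by a bounded amount from the subadditive passage time in \cite[Lemmas 3.2 and 3.3]{LZ}. Those lemmas hold in all dimensions. They give
\[
|\tau_{\{0\}}(x)-\tau_{\{0\}}(y)|\le C(|x-y|+1),\qquad\tau_{\{0\}}(x)=\mu(x)+o(|x|)\quad\text{almost surely},
\]
where $\mu$ is deterministic, Lipschitz, positively $1$-homogeneous, and positive away from $0$. It is convex by subadditivity. Let $\cS:=\{\mu<1\}$. Locally uniform convergence to $1$ on $\cS$ follows from Lemma \ref{L.basic}(i).

Mollifying $\tau_{\{0\}}$, we get a Lipschitz function $\tau=\mu+o(|x|)$ and a constant $C_1$ such that
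\begin{equation}\label{tau}
u(\tau(x)+C_1,\cdot)\ge v(\cdot-x),\qquad u(t,x)\le1-\eta_0\quad\text{for }t\le\tau(x)-C_1.
\end{equation}
We drop $\om$ from the notation. Integration of \eqref{rd} and Lemma \ref{L.basic}(ii) give
\begin{equation}\label{heat}
\int_0^t\!\!\int_{\RR^d}f(x,u(s,x))\,dx\,ds\le\int_{\RR^d}u(t,x)\,dx\le C(1+t)^d.
\end{equation}
The main point is that little of this heat is released ahead of the front. For $\delta\in(0,\frac12)$ let
\[
h_\delta(x):=\int_0^{(1-\delta)\mu(x)}f(x,u(t,x))\,dt.
\]
We claim that almost surely
\begin{equation}\label{early}
\int_{B_L}h_\delta\,dx=o(L^d)\qquad\text{as }L\to\infty.
\end{equation}

Fix $e\in\mathbb S^{d-1}$. Since $y\cdot\nabla\mu(y)=\mu(y)$, there is a small cube $Q$ centered at $e$ on which the average of $e\cdot\nabla\mu$ exceeds $(1-\frac\delta4)\mu(e)$. Fix one typical $\om$. For $y$ uniformly distributed in $LQ$, consider the triple
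\[
\big(f(y+\cdot,\cdot),\ u(\tau(y)+\cdot,y+\cdot),\ \tau(y+\cdot)-\tau(y)\big).
\]
By parabolic regularity, its laws converge along a sequence $L\to\infty$, in the locally uniform topology, to the law of some $(\tilde f,U,B)$. This law is invariant under the shifts
\[
(\tilde f,U,B)\mapsto\big(\tilde f(z+\cdot,\cdot),\ U(B(z)+\cdot,z+\cdot),\ B(z+\cdot)-B(z)\big).
\]
The reaction $\tilde f$ has the same law as $f$, and $U$ solves \eqref{rd} with reaction $\tilde f$ on $\RR\times\RR^d$. From \eqref{tau} we obtain
\begin{equation}\label{UB}
U(C_1,\cdot)\ge v,\qquad U(t,x)\le1-\eta_0\quad\text{for }t\le B(x)-C_1.
\end{equation}
The choice of $Q$, and \eqref{heat} with Fatou's lemma, give
\[
\EE B(e)>(1-\tfrac\delta4)\mu(e),\qquad\EE\int_\RR\tilde f(0,U(t,0))\,dt<\infty.
\]
Since the law of $f$ is ergodic, we can pass to an ergodic component that retains all these properties. Then $B(x)=q\cdot x+o(|x|)$ for a constant $q$ with $q\cdot e>(1-\frac\delta4)\mu(e)$. So $B(x)\ge(1-\frac\delta2)\mu(x)$ for all large $x$ in a deterministic open cone $\cC\ni e$.

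Let $\tilde u,\tilde h_\delta$ be defined as $u,h_\delta$, but for $\tilde f$. By \eqref{UB}, we have $\tilde u(t,x)\le U(t+C_1,x)$. Fix $R\ge C_1$. Then \eqref{UB} and \eqref{quasi} with $\theta'=1-\eta_0$ show that for all large $x\in\cC$,
\[
\tilde h_\delta(x)\le\kappa H_R(x),\qquad\text{where }H_R(x):=\int_{-\infty}^{B(x)-R}\tilde f(x,U(t,x))\,dt.
\]
The field $H_R$ is stationary, and $\EE H_R(0)\to0$ as $R\to\infty$ by dominated convergence. The ergodic theorem thus gives $\int_{\cC\cap B_L}\tilde h_\delta\,dx=o(L^d)$ almost surely. This event concerns only $\tilde f$, so the same holds for $h_\delta$. Finitely many such cones cover $\RR^d\setminus\{0\}$, and \eqref{early} follows.

Finally, we estimate the integral of $u(t,\cdot)$ outside $(1+3\delta)t\cS$ by Duhamel's formula. The initial datum contributes $O(1)$, and we split the source $f(x,u(s,x))$ into three parts.
\begin{itemize}
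\item The region $\{(1-\delta)\mu\le t\}$ has distance at least $c\delta t$ from the complement of $(1+3\delta)t\cS$. By \eqref{heat} and Gaussian decay, its contribution is exponentially small.
\item The region $\{(1-\delta)\mu>t\}\cap B_{2c't}$ contributes at most $\int_{B_{2c't}}h_\delta\,dx=o(t^d)$.
\item The complement of $B_{2c't}$ has an exponentially small contribution, by $f\le Mu$ and Lemma \ref{L.basic}(ii).
\end{itemize}
So this integral is $o(t^d)$. Letting $\delta\to0$ along a sequence proves the convergence in $L^1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions}, J. Eur. Math. Soc. \textbf{20} (2018), 797--864.

\bibitem{AW} D. G. Aronson and H. F. Weinberger, \emph{Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math. \textbf{30} (1978), 33--76.

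\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, and E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. \textbf{34} (2006), 1339--1369.

\bibitem{CLM} L. A. Caffarelli, K.-A. Lee, and A. Mellet, \emph{Homogenization and flame propagation in periodic excitable media: the asymptotic speed of propagation}, Comm. Pure Appl. Math. \textbf{59} (2006), 501--525.

\bibitem{CS} P. Cardaliaguet and P. E. Souganidis, \emph{On the existence of correctors for the stochastic homogenization of viscous Hamilton-Jacobi equations}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 786--794.

\bibitem{DH} M. Damron and J. Hanson, \emph{Busemann functions and infinite geodesics in two-dimensional first-passage percolation}, Comm. Math. Phys. \textbf{325} (2014), 917--963.

\bibitem{FS} W. M. Feldman and P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations}, J. Math. Pures Appl. \textbf{108} (2017), 751--782.

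\bibitem{Jin} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations}, arXiv:2612.01450.

\bibitem{KY} E. Kosygina and A. Yilmaz, \emph{Homogenization of nonconvex viscous Hamilton-Jacobi equations in stationary ergodic media in one dimension}, arXiv:2403.15963.

\bibitem{K} U. Krengel, \emph{Ergodic theorems}, de Gruyter, Berlin, 1985.

\bibitem{LZ} J. Lin and A. Zlato\v s, \emph{Stochastic homogenization for reaction-diffusion equations}, Arch. Ration. Mech. Anal. \textbf{232} (2019), 813--871. Numbering follows arXiv:1712.09674.

\bibitem{Rez} F. Rezakhanlou, \emph{Continuum limit for some growth models. II}, Ann. Probab. \textbf{29} (2001), 1329--1372.

\bibitem{ZZ1} Y. P. Zhang and A. Zlato\v s, \emph{Long time dynamics for combustion in random media}, Arch. Ration. Mech. Anal. \textbf{243} (2022), 33--94.

\bibitem{ZZ2} Y. P. Zhang and A. Zlato\v s, \emph{Quantitative homogenization for combustion in random media}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{41} (2024), 853--876.

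\bibitem{Zil} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math. \textbf{70} (2017), 1798--1809.

\bibitem{Z} A. Zlato\v s, \emph{Propagation of reactions in inhomogeneous media}, Comm. Pure Appl. Math. \textbf{70} (2017), 884--949.
\end{thebibliography}
\end{document}
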